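# Efimov's geometric law and the zero-range limit of three-body Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Efimov's geometric law for three-body Schrödinger operators with short-range potentials. For three identical bosons with a resonant pair interaction, the negative eigenvalues satisfy $E_n=-\kappa^2e^{-2\pi n/s_0}(1+O(e^{-cn}))$. For arbitrary masses and non-radial potentials we obtain a quantization rule for all small eigenvalues. We also determine the zero-range limit. For bosons, the rescaled resolvents approach in norm a log-periodic family of zero-range resolvents, which is the limit cycle predicted in physics.

## 1. Introduction

### 1.1. The problem and previous results

Consider three particles in $\mathbb R^3$ with masses $m_1,m_2,m_3$. After removing the centre of mass, the configuration space is $X=\mathbb R^6$, with the metric in which the kinetic energy is $-\Delta$. Write $\rho=|q|$ for $q\in X$.

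Pair $\alpha$ is the pair not containing particle $\alpha$. Let $(x_\alpha,y_\alpha)$ be orthonormal Jacobi coordinates: $x_\alpha$ is proportional to the relative position within the pair, and $y_\alpha$ points from the pair to particle $\alpha$. Put $\Pi_\alpha=\{x_\alpha=0\}$ and
$$H=-\Delta+\mathcal V,\qquad \mathcal V(q)=\sum_\alpha V_\alpha(x_\alpha)+W(q).$$
Throughout, the potentials are real and measurable, and for some $\delta>0$
$$|V_\alpha(x)|\le C\langle x\rangle^{-2-\delta},\qquad |W|\le C\langle\rho\rangle^{-2-\delta},\qquad h_\alpha:=-\Delta_x+V_\alpha\ge0 .\tag{1.1}$$
We may assume $\delta<1/2$. Pair $\alpha$ is *resonant* if $h_\alpha\varphi=0$ has a nonzero solution tending to zero at infinity. Let $\mathcal R$ be the set of resonant pairs. The essential spectrum of $H$ is $[0,\infty)$.

Efimov [9] predicted in 1970 that if $|\mathcal R|\ge2$, there are infinitely many negative eigenvalues $E_1\le E_2\le\cdots$. He also predicted that they obey a universal geometric law, which for identical bosons is $E_n/E_{n+1}\to e^{2\pi/s_0}\approx515$.

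Infinitude was proved by Yafaev [21]; see also [15, 19]. The best previous asymptotics, due to Sobolev [18] and Tamura [20], say that the number of eigenvalues below $E$ is $(c+o(1))|\log|E||$. Basti and Teta [7] treated two fermions and a third particle, away from the critical mass ratio. These results determine $\log|E_n|$ only up to $o(n)$. The geometric law itself was known only for solvable models: zero-range Hamiltonians [13, 10] and Born–Oppenheimer models [6]. Both [10] and [6] note that the works on potentials do not derive it.

A related problem, going back to [3], is to derive three-body zero-range Hamiltonians from rescaled potentials. Physicists expect a limit cycle rather than a limit [8, 14]. Norm resolvent convergence is known in dimension one [4], and for a regularized three-dimensional model approximated by separable interactions [5]. To our knowledge it was open for local resonant potentials in dimension three.

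Our starting point is the work of Skibsted and Wang [16]. They proved that the resolvent of a radial two-body operator with a supercritical $r^{-2}$ tail oscillates log-periodically at zero, and they anticipated similar behaviour at $N$-body thresholds. Two-cluster thresholds are studied in [17]. Here we treat the three-body break-up threshold.

### 1.2. The geometric law

**Theorem 1.** *Assume (1.1).*

*(a) Let the masses be equal and all pairs resonant. Consider $H$ on $L^2(X)$ or, for identical particles, on the bosonic subspace. There are $\kappa,c>0$ such that*
$$E_n=-\kappa^2e^{-2\pi n/s_0}\big(1+O(e^{-cn})\big),\tag{1.2}$$
*where $s_0\approx1.00624$ is the positive root of $s\cosh\frac{\pi s}2=\frac8{\sqrt3}\sinh\frac{\pi s}6$.*

*(b) Let the masses be arbitrary and the potentials rotation invariant. Consider $H$ in the subspace of angular momentum $(\ell,m)$. The equation $\det\Theta_\ell(-s^2)=0$ of Section 6, which involves only the masses and $\mathcal R$, has at most one root $s>0$. If it has one, (1.2) holds with $s$ in place of $s_0$. Otherwise there are finitely many negative eigenvalues. A root exists if $\ell=0$ and $|\mathcal R|\ge2$.*

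No assumption is made about zero-energy bound states or resonances of $H$.

### 1.3. The general results

A *sector* is the range of an orthogonal projection obtained by integrating, against a complex measure, over a compact group of symmetries of the system (rotations, reflections, permutations of identical particles). Examples are $L^2(X)$, the bosonic and fermionic subspaces, and the subspaces in Theorem 1(b). A sector has the form $L^2(\rho^5d\rho;\mathcal K)$ with $\mathcal K\subset L^2(S^5)$. We fix a sector and restrict all three-body operators to it.

**Rescaled operators.** For $0<\varepsilon\le1$ and $\mu\in\mathbb R$ let
$$H_{\varepsilon,\mu}=-\Delta+(1+\mu\varepsilon)\,\varepsilon^{-2}\mathcal V(q/\varepsilon).$$
For $\alpha\in\mathcal R$, normalize the resonance by $|x|\varphi_\alpha(x)\to1$ and put $b_\alpha=\|\nabla\varphi_\alpha\|^2/4\pi$.

**Zero-range interactions away from the origin.** We use the ground state representation, as in [2]. Let $w>0$ be homogeneous of degree $-1$, smooth off the origin and the resonant planes, and equal to $|x_\alpha|^{-1}$ near $\Pi_\alpha\setminus0$ for $\alpha\in\mathcal R$. For $f,g\in C_c^\infty(X\setminus0)$ set
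$$\mathfrak l_\mu(wf,wg)=\int_X\big(w^2\nabla\bar f\cdot\nabla g-w(\Delta w)\bar fg\big)-4\pi\mu\sum_{\alpha\in\mathcal R}b_\alpha\int_{\Pi_\alpha}\bar fg ,$$
with $\Delta w$ computed pointwise.

We write $\phi\in\mathcal D_\mu$ and $L_\mu\phi=F\in L^2_{\rm loc}(X\setminus0)$ if two conditions hold. First, $\phi/w$ is locally on $X\setminus 0$ an $H^1(w^2dq)$-limit of smooth functions. Second, $\mathfrak l_\mu(wf,\phi)=\langle wf,F\rangle$ for all $f$. This definition does not depend on $w$. It describes $-\Delta$ with the contact condition $\phi\propto|x_\alpha|^{-1}-\mu b_\alpha$ at $\Pi_\alpha$, that is, with inverse scattering lengths $\mu b_\alpha$.

**Cylinder variables.** Put $t=\log\rho$ and $\hat\psi(t)=e^{2t}\psi(e^t\,\cdot)\in\mathcal K$, with inverse $u\mapsto\check u$. Then $\|\psi\|^2=\int e^{2t}\|\hat\psi\|^2dt$. We write
$$|u|_t=\|u\|_{L^2([t,t+1];\mathcal K)},\qquad \|\psi\|_s=\|\langle\rho\rangle^s\psi\|,$$
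and $L^2_s$ for the space with the latter norm. Let $A$ be the operator on $\mathcal K$ defined by the closure of the form
$$\mathfrak a(wf)=\int_{S^5}\big(w^2|\nabla f|^2+(w^2-w\Delta w)|f|^2\big),\qquad f\in C^\infty(S^5).$$
Polar coordinates give $\mathfrak l_0(\phi)=\int(\|\hat\phi'\|^2+\mathfrak a(\hat\phi))\,dt$. Thus $\rho^2L_0$ becomes
$$P=-\partial_t^2+A .$$
We denote by $\mathcal P$ the operator $\rho^2H$ in the same variables, so that $\langle\phi,H\psi\rangle=\int\langle\hat\phi,\mathcal P\hat\psi\rangle dt$.

**The model.** The operator $A$ is bounded below and has compact resolvent (Section 3). Let $\Phi_j$ be orthonormal eigenfunctions for its nonpositive eigenvalues $-s_j^2$, where $s_j\ge0$. Let $\mathcal K_0$ be their span, and put $s_*=\sum s_j$.

Let $\mathcal S$ be the finite-dimensional space of $\mathcal K_0$-valued solutions of $P\xi=0$. It carries the Wronskian
$$\Omega(\xi_1,\xi_2)=\langle\xi_1',\xi_2\rangle-\langle\xi_1,\xi_2'\rangle .$$
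A subspace $\mathcal L\subset\mathcal S$ is *Lagrangian* if it equals its $\Omega$-orthogonal complement.

For such $\mathcal L$, let $M_{\mathcal L}=e^{-2t}P$ on $L^2(e^{2t}dt;\mathcal K_0)$, with the boundary condition that $u-\xi\to0$ at $-\infty$ for some $\xi\in\mathcal L$. This is a system of Bessel operators, limit circle at $\rho=0$ and limit point at infinity, so it is self-adjoint. Its eigenfunctions with eigenvalue $-k^2$ have the form $\sum a_jK_{is_j}(ke^t)\Phi_j$. The multiplicity of $-k^2$ is therefore the dimension of the intersection of $\mathcal L$ with the span of the functions
$$\sin\!\big(s_j(t+\log\tfrac k2)-\arg\Gamma(1+is_j)\big)\Phi_j .\tag{1.3}$$
If $s_j=0$, the sine is replaced by $t+\log\frac k2+\gamma_{\rm Euler}$. Comparison with decoupled boundary conditions, which is a finite-rank change of the resolvent, gives
$$\#\{\text{eigenvalues of }M_{\mathcal L}\text{ in }(-1,-k^2)\}=\tfrac{s_*}\pi\log\tfrac1k+O(1).\tag{1.4}$$

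From now on, $\mathcal L$ is the space of asymptotics at infinity of zero-energy solutions of $H$. It is defined, and shown to be Lagrangian, in Proposition 4.1.

**Theorem 2.** *Assume (1.1), with arbitrary masses and an arbitrary sector. If $s_*=0$, then $H$ has finitely many negative eigenvalues. If $s_*>0$, let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $M_{\mathcal L}$ in $(-1,0)$. Then there are $n_0\in\mathbb Z$ and $c>0$ such that*
$$E_{n+n_0}=\lambda_n\big(1+O(|\lambda_n|^c)\big).$$

In particular, the Sobolev–Tamura asymptotics hold with bounded remainder. The theorem includes the critical case $\min\operatorname{spec}A=0$.

Let $Z_{\varepsilon,\mu}$ be the restriction of $L_\mu$ to those $\phi\in\mathcal D_\mu$ for which $\phi,L_\mu\phi\in L^2$ and, for some $\xi\in\mathcal L$,
$$|\hat\phi-\xi(\cdot-\log\varepsilon)|_t\to0\qquad(t\to-\infty).$$

**Theorem 3.** *Assume (1.1) and $0\notin\operatorname{spec}A$. Assume also one of the following:*

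*(a) $H\psi=0$ has no nonzero solution in $L^2_{-1}$;*

*(b) $A$ has no eigenvalue in $(0,1]$.*

*Then $Z_{\varepsilon,\mu}$ is self-adjoint. There is $c>0$ such that, for all $\mu\in\mathbb R$ and $z\notin\mathbb R$,*
$$\big\|(H_{\varepsilon,\mu}-z)^{-1}(1-\pi_\varepsilon)-(Z_{\varepsilon,\mu}-z)^{-1}\big\|\le C_{\mu,z}\,\varepsilon^c .$$
*Here $\pi_\varepsilon=0$ if $\mu\ne0$. If $\mu=0$, then $\pi_\varepsilon$ is the projection onto $\ker H_{\varepsilon,0}$, which has finite rank and tends strongly to zero.*

By Proposition 6.1, the hypotheses always hold for equal masses with $|\mathcal R|\ge2$. For identical bosons the boundary condition reads
$$\phi\sim\text{const}\cdot\rho^{-2}\sin\!\big(s_0\log(\rho/\varepsilon)+\vartheta\big)\Phi_1 .$$
So $Z_{\varepsilon,\mu}$ is periodic in $\log\varepsilon$ with period $\pi/s_0$. It depends on the potentials only through the scattering length and the phase $\vartheta$, which also determines the sequence (1.2) up to a shift of index. This is Efimov's universality. For two identical fermions resonant with a third particle of the same mass, $\mathcal K_0=0$, and the limit is a single zero-range Hamiltonian.

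**Method.** Two-body resolvent convergence lets us transplant functions from the domain of $P$ to that of $\mathcal P$, with errors exponentially small in $t$. Weighted Fredholm theory, in the spirit of [12], then produces $\mathcal L$, and each small model eigenvalue produces an eigenvalue of $H$. Finally, an upper bound on the counting function with bounded remainder shows that only finitely many eigenvalues are missed. A two-body analogue of that bound is in [11].

## 2. Two-body estimates

In Sections 2 and 3, constants are uniform in $\varepsilon$ and in $\mu$ in bounded sets. Fix a pair and drop the index $\alpha$. Put $p=1$ if the pair is resonant. Otherwise put $p=0$ and $b=0$.

There is a positive $C^1$ solution of $h\varphi=0$ with $\varphi\asymp\langle x\rangle^{-p}$ and
$$\partial^j(\varphi-|x|^{-p})=O(|x|^{-p-|j|-\delta}),\qquad |j|\le1,\quad|x|\to\infty .\tag{2.1}$$
We recall the standard argument, with $G=(-\Delta)^{-1}$.

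* If $p=1$, take a real decaying solution. Iterating $\varphi=-GV\varphi$ gives $\varphi=c/|x|+O(|x|^{-1-\delta})$ and the corresponding gradient bound. Then $|\varphi|$ minimizes the nonnegative form of $h$ on $\dot H^1$. It is therefore a solution, and is positive by Harnack's inequality. The spherical mean $n(r)>0$ of $r|\varphi|$ obeys $|n''|\le Cr^{-2-\delta}n$. Integrating twice from infinity excludes $c=0$.
* If $p=0$, the Fredholm alternative solves $\varphi=1-GV\varphi$. The negative part of $\varphi$ has compact support and zero energy, so it is a decaying solution and vanishes. Harnack's inequality applies again.

Put $\varphi_\varepsilon=\varepsilon^{-p}\varphi(\cdot/\varepsilon)$, $\varphi_0=|x|^{-p}$, and $V_\varepsilon=\varepsilon^{-2}V(\cdot/\varepsilon)$. For $0\le\varepsilon\le1$,
$$\varphi_\varepsilon\asymp(\varepsilon+|x|)^{-p},\qquad|\nabla\log\varphi_\varepsilon|\le C/|x|.$$
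For $\psi=\varphi_\varepsilon u$ define $D\psi=\varphi_\varepsilon\nabla u$. Since $r^2(\varepsilon+r)^{-2p}$ is nondecreasing, integrating $\partial_r|u|^2$ from $r$ to infinity gives the uniform trace inequality
$$\sup_{r>0}\int_{|x|=r}|\psi|^2dS\le C\|\psi\|\,\|D\psi\| .\tag{2.2}$$

The form of $h_{\varepsilon,\mu}=-\Delta+(1+\mu\varepsilon)V_\varepsilon$ is $\|D\psi\|^2+\mu\varepsilon\int V_\varepsilon|\psi|^2$. Define $h_{0,\mu}$ by the closure of $\|D\psi\|^2-4\pi\mu b|u(0)|^2$, $u\in C_c^\infty$. By (2.2) there is $\Lambda$ with
$$h_{\varepsilon,\mu}+\Lambda\ge\tfrac12D^*D+1,\qquad0\le\varepsilon\le1 .\tag{2.3}$$

The operator $h_{0,\mu}$ is $-\Delta$ if $p=0$, and is the usual point interaction if $p=1$ [1, Ch. I.1 and App. F]. Its domain consists of the functions
$$\phi=\phi_r+c\,\varphi_0u_0,\qquad\phi_r\in H^2,\quad\phi_r(0)=0,\quad u_0=\zeta\cdot(1-\mu b|x|),$$
where $\zeta\in C_c^\infty$ is a fixed radial function equal to $1$ on the unit ball. The graph norm is equivalent to $\|\phi_r\|_{H^2}+|c|$.

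The next lemma is a quantitative form of a classical result [1].

**Lemma 2.1.** $\|(h_{\varepsilon,\mu}+\Lambda)^{-1}-(h_{0,\mu}+\Lambda)^{-1}\|\le C\varepsilon^\delta$.

*Proof.* Take $\phi$ as above, with graph norm one. Put $\phi_\varepsilon=\phi_r+c\varphi_\varepsilon u_0\in H^2$ and $\gamma_\varepsilon=\varphi_\varepsilon/\varphi_0$. Since $|\gamma_\varepsilon-1|\le C(\varepsilon/|x|)^\delta$, we have $\|\phi_\varepsilon-\phi\|\le C\varepsilon^\delta$. We claim that
$$|\langle\psi,h_{\varepsilon,\mu}\phi_\varepsilon-h_{0,\mu}\phi\rangle|\le C\varepsilon^\delta(\|\psi\|+\|D\psi\|),\qquad\psi=\varphi_\varepsilon u\in H^1 .$$
The lemma follows from this and (2.3) by taking $\psi=\phi_\varepsilon-(h_{\varepsilon,\mu}+\Lambda)^{-1}(h_{0,\mu}+\Lambda)\phi$.

The regular part contributes $(1+\mu\varepsilon)\langle\psi,V_\varepsilon\phi_r\rangle$. Since $|\phi_r|\le C|x|^{1/2}$, this is at most $C\varepsilon^\delta\int|\psi||x|^{-3/2-\delta}$. Use (2.2) for $|x|<1$ and Cauchy–Schwarz for $|x|>1$.

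The other part contributes $c$ times
$$(\gamma_\varepsilon-1)h_{0,\mu}(\varphi_0u_0)-2\varphi_0\nabla\gamma_\varepsilon\cdot\nabla u_0+\mu\varepsilon V_\varepsilon\varphi_\varepsilon u_0 .$$
Here $h_{0,\mu}(\varphi_0u_0)$ vanishes on the unit ball, and $\|\varepsilon V_\varepsilon\|_{L^2}=O(\varepsilon^{1/2})$. So, up to an $L^2$ error $O(\varepsilon^\delta)$, the expression is zero if $p=0$. If $p=1$, it is $\zeta F_\varepsilon/\varphi_\varepsilon$ up to the same error, where
$$F_\varepsilon=\varepsilon^{-3}F(\cdot/\varepsilon),\qquad F=\mu b|x|^{-2}\partial_r(\gamma_1^2)+\mu V\varphi^2 .$$
We have $|F|\le C|x|^{-1}\langle x\rangle^{-2-\delta}$ and $\int F=4\pi\mu b-\mu\|\nabla\varphi\|^2=0$. Hence $F=\operatorname{div}B$, where $B=-\nabla GF=O(|x|^{-1}\langle x\rangle^{-1-\delta})$. With $B_\varepsilon=\varepsilon^{-2}B(\cdot/\varepsilon)$,
$$\langle\psi,\zeta F_\varepsilon/\varphi_\varepsilon\rangle=-\int B_\varepsilon\cdot\nabla(\zeta\bar u),\qquad|B_\varepsilon|/\varphi_\varepsilon\le C\varepsilon^\delta|x|^{-1-\delta}.$$
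Since $|x|^{-1-\delta}\in L^2_{\rm loc}$, the claim follows. ∎

## 3. Local three-body estimates

Let $H^\alpha_{\varepsilon,\mu}=h_{\alpha,\varepsilon,\mu}-\Delta_{y_\alpha}$ on $L^2(X)$. Define $D_\alpha$ like $D$, using the full gradient. Then (2.2), integrated in $y_\alpha$, and (2.3) hold for these operators.

Lemma 2.1 also holds for them. Indeed, a Fourier transform in $y_\alpha$ replaces $\Lambda$ by $\Lambda'\ge\Lambda$. This multiplies the resolvent difference on each side by a contraction of the form $(h+\Lambda)(h+\Lambda')^{-1}$.

Call a smooth real function $J$ *$\alpha$-admissible* if its derivatives of order at most two are bounded and $|\nabla_{x_\alpha}J|\le C|x_\alpha|$. Radial cutoffs are admissible. Such a $J$ preserves the domain of $H^\alpha_{\varepsilon,\mu}$, and
$$[H^\alpha_{\varepsilon,\mu},J]=-2\nabla J\cdot D_\alpha-\Delta J-2\nabla J\cdot\nabla\log\varphi_{\alpha,\varepsilon}.\tag{3.1}$$
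The coefficients are bounded uniformly for $0\le\varepsilon\le1$. For $\varepsilon=0$, (3.1) follows by integrating by parts in the form, because $\operatorname{div}(\varphi_0^2\nabla J)=O(\varphi_0^2)$ has no singular part.

The localization (IMS) formula says that the form evaluated at $J\psi$ equals $\operatorname{Re}\langle J^2\psi,H^\alpha_{\varepsilon,\mu}\psi\rangle+\|\psi\nabla J\|^2$. With (2.3) this gives
$$\|D_\alpha(J\psi)\|\le C_J\big(\|\psi\|_{L^2(\operatorname{supp}J)}+\|H^\alpha_{\varepsilon,\mu}\psi\|_{L^2(\operatorname{supp}J)}\big).\tag{3.2}$$

Away from the other two planes, the forms of $L_\mu$ and $H^\alpha_{0,\mu}$ agree, so (3.1) and (3.2) apply there to $L_\mu$. By (2.2), a set bounded in the form norm of $A$ has uniformly small mass near the planes. Rellich's theorem on the rest of the sphere shows that $A$ has compact resolvent.

Fix a partition $J_0^2+\sum_\alpha J_\alpha^2=1$ as follows. The function $J_0$ is supported in $\{\rho\le\frac12\}$. Each $J_\alpha$ is $\alpha$-admissible and homogeneous of degree zero for $\rho\ge\frac12$. On $\operatorname{supp}J_\alpha$ we have $|x_\beta|\ge c\langle\rho\rangle$ for $\beta\ne\alpha$.

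**Lemma 3.1.** *For some $C_0$, the form $Q(\psi)=\langle\psi,H\psi\rangle+C_0\|\psi\|_{-1}^2$ satisfies*
$$\|\partial_\rho\psi\|^2+\|\psi\|_{-1}^2\le CQ(\psi),\qquad\int|\mathcal V||\psi|^2\le C\|\psi\|\,Q(\psi)^{1/2}.\tag{3.3}$$

*Proof.* On $\operatorname{supp}J_\alpha$ we have $\mathcal V-V_\alpha=O(\langle\rho\rangle^{-2})$. Localization therefore gives, with $\varepsilon=1$,
$$Q(\psi)\ge\|\nabla(J_0\psi)\|^2+\sum_\alpha\|D_\alpha(J_\alpha\psi)\|^2+\|\psi\|_{-1}^2 .$$
The first bound follows from $\partial_\rho\log\varphi_\alpha(x_\alpha)=O(1/\rho)$. The second follows from (2.2) applied to $J_\alpha\psi$. ∎

Put $H^\eta=H+\eta\mathcal V$. Let $\zeta$ be a cutoff supported in a shell $S=\{\langle\rho\rangle\asymp R\}$, with $|\nabla\zeta|\le C/R$, and suppose $|\eta|R\le C$. The localization formula and (3.3) give
$$Q(\zeta\psi)^{1/2}\le C\big(R^{-1}\|\psi\|_{L^2(S)}+R\|H^\eta\psi\|_{L^2(S)}\big).$$
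We use two consequences. First, with $S_t=\{e^{t-1}<\rho<e^{t+2}\}$,
$$|\hat\psi'|_t\le C\big(e^{-t}\|\psi\|_{L^2(S_t)}+e^t\|H^\eta\psi\|_{L^2(S_t)}\big)\qquad(t\ge0,\ |\eta|e^t\le C).\tag{3.4}$$
By (3.2) and scaling, (3.4) also holds for $t\le0$ with $L_\mu$ in place of $H^\eta$. Second, if $|\eta|\langle\rho\rangle\le C$ on $\operatorname{supp}\psi$, summation over dyadic shells gives
$$\big\||\mathcal V|^{1/2}\psi\big\|_{s-1/2}\le C_s\big(\|\psi\|_{s-1}+\|H^\eta\psi\|_{s+1}\big).\tag{3.5}$$

**Lemma 3.2 (transplantation).** *Let $\phi\in\mathcal D_\mu$ be supported in $\{\rho\ge1\}$, with $\phi,L_\mu\phi\in L^2$. There is $\phi_\varepsilon\in H^2(X)$, linear in $\phi$ and supported in $\{\rho\ge\frac12\}$, such that*
$$\|\phi_\varepsilon-\phi\|+\|H_{\varepsilon,\mu}\phi_\varepsilon-L_\mu\phi\|\le C\varepsilon^\delta(\|\phi\|+\|L_\mu\phi\|).$$
*For $\phi$ supported in $\{1\le\rho\le e^2\}$, we can take $\phi_\varepsilon$ supported in $\{\frac12\le\rho\le e^3\}$.*

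*Proof.* Normalize $\|\phi\|+\|L_\mu\phi\|=1$. By (3.1), (3.2) and exhaustion by compactly supported cutoffs, $\phi_\alpha=J_\alpha^2\phi$ lies in the domain of $H^\alpha_{0,\mu}$ with bounded graph norm. Put
$$\psi_\alpha=(H^\alpha_{\varepsilon,\mu}+\Lambda)^{-1}(H^\alpha_{0,\mu}+\Lambda)\phi_\alpha .$$
By Lemma 2.1, $\|\psi_\alpha-\phi_\alpha\|\le C\varepsilon^\delta$.

Choose an $\alpha$-admissible $\tilde J_\alpha$ equal to $1$ on a uniform neighbourhood of all possible supports of $\phi_\alpha$. Take it supported in the required radial range and in $\{|x_\beta|\ge c'\rho,\ \beta\ne\alpha\}$. Then
$$(H_{\varepsilon,\mu}+\Lambda)\tilde J_\alpha\psi_\alpha=(L_\mu+\Lambda)\phi_\alpha+[H^\alpha_{\varepsilon,\mu},\tilde J_\alpha]\psi_\alpha+(H_{\varepsilon,\mu}-H^\alpha_{\varepsilon,\mu})\tilde J_\alpha\psi_\alpha .$$
The last term is $O(\varepsilon^\delta)$ by (1.1). Near $\operatorname{supp}\nabla\tilde J_\alpha$, the function $\psi_\alpha$ has norm $O(\varepsilon^\delta)$ and solves $(H^\alpha_{\varepsilon,\mu}+\Lambda)\psi_\alpha=0$. So the commutator term is $O(\varepsilon^\delta)$ by (3.1) and (3.2). Let $\phi_\varepsilon$ be the projection of $\sum\tilde J_\alpha\psi_\alpha$ onto the sector. ∎

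Now let $u$ lie locally in the domain of $P$. Write $u=\sum_{j\in\mathbb Z}\zeta(\cdot-j)u$, with $\zeta\in C_c^\infty(0,2)$. For each $j\ge1$, translate the $j$-th term by $-j$, apply Lemma 3.2 with $\varepsilon=e^{-j}$ and $\mu=0$, and translate back. Call the sum of the results $\mathcal Ju$.

The map $\mathcal J$ is linear, and $\mathcal Ju$ is locally $H^2$ and supported in $\{t\ge0\}$. For $t\ge0$,
$$|\mathcal Ju-u|_t+|\mathcal P\mathcal Ju-Pu|_t\le Ce^{-\delta t}\Big(\int_{t-5}^{t+5}\big(\|u\|^2+\|Pu\|^2\big)\Big)^{1/2}.\tag{3.6}$$
Here we used that $u'$ is locally controlled by $u$ and $Pu$, since $A$ is bounded below.

## 4. Zero-energy solutions

Fix $0<\sigma\le\delta/2$ so small that $A$ has no eigenvalue in $(0,\sigma^2]\cup(1,(1+\sigma)^2]$. Let $\mathcal H_\tau=e^{-\tau t}L^2(\mathbb R;\mathcal K)$. For functions supported in $\{\rho\ge1\}$,
$$\|\psi\|_{\tau-1}\asymp\|\hat\psi\|_{\mathcal H_\tau},\qquad\|H\psi\|_{\tau+1}\asymp\|\mathcal P\hat\psi\|_{\mathcal H_\tau}.$$
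If $\tau\ne0$ and $\tau^2\notin\operatorname{spec}A$, then $P$ has a bounded inverse on $\mathcal H_\tau$. This follows by Fourier transform, since $|(\nu+i\tau)^2+\lambda|\ge c(1+\nu^2+|\lambda|)$ for $\nu\in\mathbb R$ and $\lambda\in\operatorname{spec}A$.

Let $\chi$ be smooth and increase from $0$ to $1$ on $[0,1]$. Put $\chi_T=\chi(t-T)$, regarded also as a radial function on $X$. Define
$$B_T(u,v)=\int\chi_T'\big(\langle u',v\rangle-\langle u,v'\rangle\big)dt,\qquad\text{so that}\qquad\langle[\Delta,\chi_T]\phi,\psi\rangle=B_T(\hat\phi,\hat\psi).$$
The derivative can be moved onto either factor. Hence, for $\xi_1,\xi_2\in\mathcal S$,
$$|B_T(u,v)-\Omega(\xi_1,\xi_2)|\le C(|u|_T+|u'|_T)\,|v-\xi_2|_T+C|u-\xi_1|_T\,|\xi_2|_T .\tag{4.1}$$

For $v$ supported in $\{t\ge0\}$ we have
$$\langle v,Pu\rangle=\langle\mathcal Pv,\mathcal Ju\rangle+\langle v,Pu-\mathcal P\mathcal Ju\rangle .\tag{4.2}$$
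This holds if $u$ has compact support. It also holds if $v,\mathcal Pv\in\mathcal H_\tau$ and $u,Pu\in\mathcal H_{-\tau}$, because the boundary term $B_T$ then tends to zero by (3.4).

**Proposition 4.1.** *Let $\mathcal N=\{\psi\in L^2_{-1-\sigma}:H\psi=0\}$.*

*(i) For $\psi\in\mathcal N$ there is a unique $\xi_\psi\in\mathcal S$ with $e^{\sigma t}(\hat\psi-\xi_\psi)\in L^2(\mathbb R_+;\mathcal K)$.*

*(ii) If $g\in L^2_{1+\sigma}$ and $g\perp\mathcal N$, then $g=H\phi$ with $\|\phi\|_{\sigma-1}\le C\|g\|_{1+\sigma}$. The space $\mathcal N_-=\{\psi\in\mathcal N:\xi_\psi=0\}$ is finite-dimensional.*

*(iii) The space $\mathcal L=\{\xi_\psi:\psi\in\mathcal N\}$ is Lagrangian.*

*(iv) If $A$ has no eigenvalue in $(0,1]$, then $\mathcal N_-=\ker H\subset L^2_\sigma$.*

*Proof.* (i) Let $v=\chi_0\hat\psi\in\mathcal H_{-\sigma}$. Then $\mathcal Pv$ has compact support. For compactly supported $u$ in the domain of $P$, (4.2), (3.6) and $\delta\ge2\sigma$ give
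$$|\langle v,Pu\rangle|\le C\big(\|u\|_{\mathcal H_{-\sigma}}+\|Pu\|_{\mathcal H_{-\sigma}}\big)\le C\|Pu\|_{\mathcal H_{-\sigma}} .$$
So there is $v_1\in\mathcal H_\sigma$ with $\langle v-v_1,Pu\rangle=0$ for all such $u$. The component of $v-v_1$ along an eigenfunction of $A$ with eigenvalue $\lambda$ solves $f''=\lambda f$ on $\mathbb R$ and lies in $e^{\sigma|t|}L^2$. It vanishes if $\lambda>\sigma^2$. Thus $v-v_1\in\mathcal S$. Uniqueness holds because no nonzero element of $\mathcal S$ decays.

(ii) Let $v,\mathcal Pv\in\mathcal H_\sigma$, with $v$ supported in $\{t\ge T_0\}$. Apply (4.2) with $Pu$ ranging over $\mathcal H_{-\sigma}$. This gives
$$\|v\|_{\mathcal H_\sigma}\le C\|\mathcal Pv\|_{\mathcal H_\sigma}+Ce^{-\delta T_0}\|v\|_{\mathcal H_\sigma}.$$
Take $T_0$ large. By interior elliptic estimates, every $\phi\in L^2_{\sigma-1}$ with $H\phi\in L^2_{\sigma+1}$ satisfies
$$\|\phi\|_{\sigma-1}\le C\|H\phi\|_{\sigma+1}+C\|\phi\|_{L^2(\rho<R_0)}$$
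for a fixed $R_0$. The last term is compact relative to the graph norm. So $H$, as a map from this graph space to $L^2_{\sigma+1}$, has closed range and finite-dimensional kernel. That kernel is $\mathcal N_-$. Testing against $C_c^\infty$ shows that the annihilator of the range lies in $\mathcal N$. This proves (ii).

(iii) Suppose $H\psi_i\in L^2_{1+\sigma}$ and $e^{\sigma t}(\hat\psi_i-\xi_i)\in L^2(\mathbb R_+)$ for $i=1,2$. Insert $1-\chi_T$ and let $T\to\infty$. By (3.4) and (4.1),
$$\langle\psi_1,H\psi_2\rangle-\langle H\psi_1,\psi_2\rangle=\Omega(\xi_1,\xi_2).$$
In particular, $\Omega$ vanishes on $\mathcal L$.

Conversely, let $\xi$ be $\Omega$-orthogonal to $\mathcal L$, and put $\hat\psi_1=\mathcal J\xi$. By (3.6) the last identity applies to $\psi_1$, and it shows that $H\psi_1\perp\mathcal N$. By (ii), $H\psi_1=H\phi$ for some $\phi\in L^2_{\sigma-1}$. Then $\psi_1-\phi\in\mathcal N$ has asymptotics $\xi$, so $\xi\in\mathcal L$.

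(iv) Let $\psi\in\mathcal N_-$, and suppose $v=\chi_0\hat\psi\in\mathcal H_\tau$ with $\sigma\le\tau<1+\sigma$. The argument of (i) now gives $v_1\in\mathcal H_{\tau'}$, where $\tau'=\min(\tau+\delta,1+\sigma)$. Each component of $v-v_1$ decays at $+\infty$, so it is a multiple of $e^{-\sqrt\lambda\,t}$ with $\sqrt\lambda>1+\sigma$. The growth bound at $-\infty$ forces this multiple to vanish. Iterating, we get $v\in\mathcal H_{1+\sigma}$, that is, $\psi\in L^2_\sigma$. The inclusion $\ker H\subset\mathcal N_-$ is clear. ∎

Fix a linear map $\xi\mapsto\psi_\xi$ from $\mathcal L$ to $\mathcal N$ such that $\psi_\xi$ has asymptotics $\xi$.

## 5. Proof of Theorem 2

**Proposition 5.1.** *For small $k>0$, the number of eigenvalues of $H$ below $-k^2$ is at most $\frac{s_*}\pi\log\frac1k+C$.*

*Proof.* We show that $H+k^2\ge0$ on a subspace of $C_c^\infty$ of at most that codimension. Fix $K>0$ with $A+K\ge0$, and define $T$ by $k^2e^{2T}=K$.

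Take radial cutoffs with $\zeta_0^2+\zeta_1^2=1$, where $\zeta_1$ rises from $0$ to $1$ on $T_0\le t\le T_0+1$ with a fixed profile. We choose $T_0>0$ below. With $v=\zeta_1\hat\psi$, localization gives
$$\langle\psi,(H+k^2)\psi\rangle\ge\langle\zeta_0\psi,(H-C_1)\zeta_0\psi\rangle+\langle v,(\mathcal P+U)v\rangle,$$
where $U=K1_{\mathbb R\setminus[0,T]}-C_11_{[T_0,T_0+1]}$. The first term lives on a fixed ball. It is nonnegative on a subspace of finite codimension independent of $k$.

By (3.3) and a cutoff argument, $\langle f,\mathcal Pf\rangle\ge-C_0\|f\|^2$ whenever $f,\mathcal Pf\in L^2(dt)$ and $f$ is supported in $\{t\ge0\}$. Choose $\Lambda_1>0$, independent of $T_0$ and $k$, such that
$$\tilde{\mathcal P}:=\mathcal P+U+\Lambda_1\ge0\ \text{ on these }f,\qquad P+U+\Lambda_1\ge1 .$$
Put
$$u=\Lambda_1(P+U+\Lambda_1)^{-1}v,\qquad g=(P+U)u,\qquad\text{so that}\quad v=u+g/\Lambda_1 .$$
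Expand $\langle v-\mathcal Ju,\tilde{\mathcal P}(v-\mathcal Ju)\rangle\ge0$ and use (3.6):
$$\langle v,\tilde{\mathcal P}v\rangle\ge\operatorname{Re}\langle2v-\mathcal Ju,\tilde{\mathcal P}\mathcal Ju\rangle\ge\operatorname{Re}\langle2v-u,\Lambda_1v\rangle-\mathcal E .$$
These inner products are integrals over $t\ge0$, so we can take
$$\mathcal E=C_2\int_{-5}^\infty e^{-\delta t}\big(\|u\|^2+\|g\|^2\big)dt,$$
with $C_2$ independent of $T_0$ and $k$. Subtracting $\Lambda_1\|v\|^2$ gives
$$\langle v,(\mathcal P+U)v\rangle\ge\langle u,(P+U)u\rangle+\Lambda_1^{-1}\|g\|^2-\mathcal E .$$

Fix $T_0$ with $C_2e^{-\delta T_0}\le\Lambda_1^{-1}$. The part of $\mathcal E$ involving $g$ on $t\ge T_0$ is then absorbed. For $t<T_0$ we have $v=0$, so $g=-\Lambda_1u$. Therefore
$$\langle v,(\mathcal P+U)v\rangle\ge\big\langle u,\big(P+K1_{\mathbb R\setminus[0,T]}-C_3e^{-\delta|t|}\big)u\big\rangle .$$
Since $u$ depends linearly on $\psi$, it remains to count the negative eigenvalues of the operator on the right.

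That operator is a direct sum of scalar operators indexed by the eigenvalues $\lambda$ of $A$. All but finitely many of them are nonnegative. In each of the others, imposing Dirichlet conditions at $0$ and $T$ changes the count by at most two. By Bargmann's bound, the two half-lines contribute $O(1)$, and so does $[0,T]$ if $\lambda\ge0$. If $\lambda=-s_j^2<0$, the Prüfer angle on $[0,T]$ has derivative $s_j+O(e^{-\delta t})$, so the count is $s_jT/\pi+O(1)$. ∎

**Proposition 5.2.** *Let $u$ be a normalized eigenfunction of $M_{\mathcal L}$ with eigenvalue $-k^2$, where $k$ is small. There is $\Psi\in H^2(X)$ with*
$$\|\Psi-\check u\|\le Ck^{\sigma/2},\qquad\|(H+k^2)\Psi\|\le Ck^{2+\sigma/2}.$$

*Proof.* Put $T=\log(1/k)$. We have $u=\sum a_jK_{is_j}(ke^t)\Phi_j$ with $|a_j|\le Ck$. The standard expansions of $K_{is}$ show that the boundary value $\xi\in\mathcal L$ of $u$ has size $O(kT)$ in any fixed norm on $\mathcal S$. They also give
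$$\|u(t)\|\le CkTe^{-ke^t}\quad(t\ge-5),\qquad\|u(t)-\xi(t)\|\le CkT(ke^t)^2\quad(-5\le t\le T+5).$$
Put $y=\hat\psi_\xi-\mathcal J\xi$. By Proposition 4.1(i), (3.4) and (3.6),
$$|y|_t+|y'|_t+|\mathcal Py|_t\le CkTe^{-\sigma t}\qquad(t\ge0).$$

Define
$$\hat\Psi=\mathcal Ju+(1-\chi_T)y,\qquad F=(\mathcal P+k^2e^{2t})\hat\Psi .$$
Then $|\hat\Psi-u|_t\le CkTe^{-\sigma t}e^{-cke^t}$ for $t\ge0$. On $\{\rho<1\}$ we have $\Psi=\psi_\xi$, and both $\Psi$ and $\check u$ have norm $O(kT)$ there. Hence $\|\Psi-\check u\|\le CTk^\sigma$.

For $0\le t\le T$ we have $\hat\Psi=\hat\psi_\xi+\mathcal J(u-\xi)$. Since $\mathcal P\hat\psi_\xi=0$ and $P(u-\xi)=-k^2e^{2t}u$,
$$F=(\mathcal P\mathcal J-P)(u-\xi)+k^2e^{2t}(\hat\Psi-u).$$
Thus $|F|_t\le CkT(ke^t)^2e^{-\sigma t}$ for $0\le t\le T-1$. For $t\ge T-1$ we use instead
$$F=(\mathcal P\mathcal J-P)u+k^2e^{2t}(\mathcal Ju-u)+(\mathcal P+k^2e^{2t})(1-\chi_T)y,$$
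which gives $|F|_t\le CkTe^{-\sigma t}$. Consequently
$$\|(H+k^2)\Psi\|^2=k^4\|\psi_\xi\|^2_{L^2(\rho<1)}+\int_0^\infty e^{-2t}\|F\|^2dt\le C(Tk^{2+\sigma})^2 .\qquad∎$$

**Proof of Theorem 2.** If $s_*=0$, Proposition 5.1 gives the result. Suppose $s_*>0$, and put
$$I_n=\{E<0:\ |\log(E/\lambda_n)|\le|\lambda_n|^{\sigma/8}\}.$$
By (1.4), an interval of logarithmic length one contains a bounded number of the $\lambda_n$. So each component $I$ of $\bigcup I_n$ close to zero contains a bounded number of them. Its logarithmic length is $O(|\lambda_n|^{\sigma/8})$ for any $\lambda_n\in I$.

Let $u_n$ be orthonormal eigenfunctions of $M_{\mathcal L}$, and let $\Psi_n$ be given by Proposition 5.2. If $\lambda_n\in I$, the spectral theorem gives
$$\|1_I(H)\Psi_n-\check u_n\|\le C|\lambda_n|^{\sigma/8}.$$
For $I$ close to zero, the vectors $1_I(H)\Psi_n$ with $\lambda_n\in I$ are therefore linearly independent. So $I$ contains at least as many eigenvalues of $H$ as of $M_{\mathcal L}$.

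It follows that the integer
$$\#\{n:E_n\le\max I\}-\#\{n:\lambda_n\le\max I\}$$
is eventually nondecreasing as $I$ approaches zero. It is bounded above by Proposition 5.1 and (1.4), so it is eventually a constant $n_0$. From then on, $H$ has no eigenvalues between the components, and the two operators have equally many eigenvalues in each component. Thus $E_{n+n_0}$ and $\lambda_n$ lie in the same component. ∎

## 6. The angular operator and the proof of Theorem 1

This section puts Efimov's hyperangular computation [9, 14] into the form we need. We consider $A$ on all of $L^2(S^5)$. It is rotation invariant even if the potentials are not.

Write $|x_\alpha|=\sin\theta_\alpha$ on $S^5$, and $\Sigma_\alpha=\Pi_\alpha\cap S^5$. Let $M=m_1+m_2+m_3$. On $\Sigma_\alpha$, for $\beta\ne\alpha$, we have $y_\beta=-\cos\theta_{\alpha\beta}\,y_\alpha$, where
$$\cos^2\theta_{\alpha\beta}=\frac{m_\alpha m_\beta}{(M-m_\alpha)(M-m_\beta)},\qquad0<\theta_{\alpha\beta}<\frac\pi2 .$$
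For $\lambda\le1$, let $f$ solve
$$f''=\big(\ell(\ell+1)\cos^{-2}\theta-\lambda\big)f,\qquad f(0)=1,\quad f(\pi/2)=0 .$$
Put $d=-f'(0)$ and $g_{\alpha\beta}=2f(\theta_{\alpha\beta})/\sin2\theta_{\alpha\beta}$. Define $\Theta_\ell(\lambda)$ to be the matrix indexed by $\mathcal R$ with diagonal entries $d$ and off-diagonal entries $-(-1)^\ell g_{\alpha\beta}$.

**Proposition 6.1.** *(i) For $\lambda\le1$, the multiplicity of $\lambda$ as an eigenvalue of $A$ in angular momentum $(\ell,m)$ is $\dim\ker\Theta_\ell(\lambda)$.*

*(ii) For each $(\ell,m)$, $A$ has at most one nonpositive eigenvalue, counted with multiplicity. It has a negative one if $\ell=0$ and $|\mathcal R|\ge2$.*

*(iii) For equal masses and $|\mathcal R|\ge2$, this negative eigenvalue is the only eigenvalue of $A$ in $(-\infty,1]$. Its eigenfunction is invariant under the permutations preserving $\mathcal R$. If $|\mathcal R|=3$, the eigenvalue is $-s_0^2$.*

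*Proof.* (i) The function
$$F_\alpha=\frac{f(\theta_\alpha)}{\sin\theta_\alpha\cos\theta_\alpha}\,Y_{\ell m}(y_\alpha/|y_\alpha|)$$
is smooth off $\Sigma_\alpha$ and solves $(-\Delta_{S^5}+4-\lambda)F_\alpha=4\pi Y_{\ell m}\delta_{\Sigma_\alpha}$.

Suppose $A\Phi=\lambda\Phi$, with $\Phi$ of angular momentum $(\ell,m)$. Then $(-\Delta_{S^5}+4-\lambda)\Phi$ lies in $H^{-2}$ and is supported on the spheres $\Sigma_\alpha$, $\alpha\in\mathcal R$. These have codimension three, so a smooth function vanishing on them is an $H^2$-limit of functions vanishing near them. The distribution is therefore a sum of single layers. By symmetry, their densities are multiples of $Y_{\ell m}$. Since $-\Delta_{S^5}+4-\lambda$ is injective, $\Phi=\Phi_c:=\sum c_\alpha F_\alpha$ for a unique $c\in\mathbb C^{\mathcal R}$.

For any $c$, the function $\Phi_c/w$ is Lipschitz, so $\Phi_c$ lies in the form domain. Near $\Sigma_\alpha$,
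$$\Phi_c/w=\big(c_\alpha-\theta_\alpha(\Theta_\ell c)_\alpha\big)Y_{\ell m}+O(\theta_\alpha^2).$$
Integrating by parts outside shrinking tubes gives, for Lipschitz $u$,
$$\mathfrak a(wu,\Phi_c)-\lambda\langle wu,\Phi_c\rangle=4\pi\sum_{\alpha\in\mathcal R}(\Theta_\ell c)_\alpha\int_{\Sigma_\alpha}\bar u\,Y_{\ell m}.\tag{6.1}$$
This proves (i).

(ii) Apply (6.1) to the functions $\Phi_c$ for two values of $\lambda$, and subtract. This gives $4\pi\langle c,\Theta_\ell'(\lambda)c\rangle=-\|\Phi_c\|^2$, so $\Theta_\ell$ is strictly decreasing.

If $\lambda\le\ell(\ell+1)$, then $f$ is positive and convex, so $f\le1-2\theta/\pi$. Moreover $d\ge\int\big(f'^2+(\ell(\ell+1)-\lambda)f^2\big)$. Hence $d>0$, and
$$d\ge\sqrt{\ell(\ell+1)-\lambda},\qquad 0<g_{\alpha\beta}\le\frac2\pi\,\frac{\pi-2\theta_{\alpha\beta}}{\sin2\theta_{\alpha\beta}} .\tag{6.2}$$
In particular, $g_{\alpha\beta}\le4/(3\sqrt3)<1$ if $\theta_{\alpha\beta}\ge\pi/3$. Also $\Theta_\ell(\lambda)>0$ for very negative $\lambda$. So the number of eigenvalues of $A$ in $(-\infty,\lambda]$ with angular momentum $(\ell,m)$ equals the number of nonpositive eigenvalues of $\Theta_\ell(\lambda)$.

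Take $\lambda=0$. If $|\mathcal R|\le2$, this number is at most one because $d>0$. Let $|\mathcal R|=3$.

* The matrix with zero diagonal and off-diagonal entries $g_{\alpha\beta}$ has trace zero and positive determinant. It thus has exactly one positive eigenvalue, which settles even $\ell$.
* For odd $\ell$, let $\alpha,\beta$ be the two lightest particles. Then $\theta_{\alpha\beta}\ge\pi/3$, and the corresponding $2\times2$ block of $\Theta_\ell(0)$ is positive definite by (6.2).

For $\ell=0$ we have $f=1-2\theta/\pi$, so $g_{\alpha\beta}>2/\pi=d$. Hence $\Theta_0(0)$ has a negative eigenvalue if $|\mathcal R|\ge2$.

(iii) Now all $\theta_{\alpha\beta}$ equal $\pi/3$; write $g=g_{\alpha\beta}$. Take $\lambda=1$. By (6.2), $\Theta_\ell\ge d-g>0$ for odd $\ell$, and $\Theta_\ell\ge d-2g>\sqrt5-2$ for even $\ell\ge2$. For $\ell=0$ we have $f=\cos\theta$, so $d=0$ and $g>0$. Then $\Theta_0(1)$ has exactly one nonpositive eigenvalue.

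At the negative eigenvalue $\lambda=-s^2$ of $A$, the kernel of $\Theta_0$ is spanned by $c=(1,\dots,1)$, which gives the stated invariance. There $f=\sinh(s(\frac\pi2-\theta))/\sinh\frac{s\pi}2$. For $|\mathcal R|=3$, the equation $d=2g$ is the one defining $s_0$. ∎

**Proof of Theorem 1.** In each case, Proposition 6.1 shows that either $s_*=0$, or $\mathcal K_0=\mathbb C\Phi_1$ with $A\Phi_1=-s^2\Phi_1$ for the stated $s>0$. In the second case every Lagrangian subspace has the form $\mathbb C\sin(st+\vartheta)\Phi_1$, with $\vartheta$ real. By (1.3), the negative eigenvalues of $M_{\mathcal L}$ are simple and equal
$$-4\exp\Big(\frac2s\big(\vartheta+\arg\Gamma(1+is)-n\pi\big)\Big),\qquad n\in\mathbb Z .$$
Now apply Theorem 2. ∎

## 7. Proof of Theorem 3

Assume the hypotheses of Theorem 3 and fix $\mu$. Since $0\notin\operatorname{spec}A$, the elements of $\mathcal S$ are bounded. The norm $|\xi|=\sup_t\|\xi(t)\|$ is translation invariant and is comparable to $|\xi|_t$ uniformly in $t$. Put $\mathcal L_\varepsilon=\{\xi(\cdot-\log\varepsilon):\xi\in\mathcal L\}$.

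In case (a), $\mathcal N_-=0$. So in both cases $\mathcal N_-=\ker H\subset L^2_\sigma$, and this space is finite-dimensional. By scaling,
$$\|\pi_\varepsilon\phi\|\le\|\phi\|_{L^2(\rho<r)}+C(\varepsilon/r)^\sigma\|\phi\|\qquad(r>0).\tag{7.1}$$
In particular, $\pi_\varepsilon\to0$ strongly.

**Proposition 7.1.** *Let $\varepsilon$ be small, $\pi_\varepsilon\psi=0$, and $\|\psi\|+\|H_{\varepsilon,\mu}\psi\|\le1$. There is $\xi\in\mathcal L_\varepsilon$ with $|\xi|\le C$ such that, for $\varepsilon\le r=e^t\le e^{-1}$,*
$$\|\psi\|_{L^2(\rho<er)}\le C(r+\varepsilon^\sigma),\qquad|\hat\psi-\xi|_t\le C(r^\sigma+\varepsilon^\sigma/r).\tag{7.2}$$

*Proof.* Put $R=e^T=1/\varepsilon$ and $\eta=\mu\varepsilon$. Replace $\psi$ by $\varepsilon^2\psi(\varepsilon\,\cdot)$, which translates $\hat\psi$ by $T$. Then $\|\psi\|\le R$ and $\|H^\eta\psi\|\le\varepsilon$. By (3.4), the function $\psi^c=(1-\chi_T)\psi$ satisfies $\|H^\eta\psi^c\|\le C\varepsilon$.

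Write
$$\psi^c=\psi_\xi+\psi_-+\psi_1,\qquad\xi\in\mathcal L,\quad\psi_-\in\mathcal N_-,$$
where $\psi_\xi+\psi_-$ is the point of $\mathcal N$ nearest to $\psi^c$ in $L^2_{-1-\sigma}$. Set
$$a=\|\psi_-\|,\qquad d=\|\psi_1\|_{-1-\sigma},\qquad Y=\|\psi-\psi_-\|_{-\sigma}.$$

*Step 1: $a\le C(1+Y)$.* We have $\|\psi_-\|_\sigma\le Ca$. If $\mu=0$, then $\psi\perp\psi_-$, so $a^2\le CaY$. If $\mu\ne0$, then $\eta\langle\psi_-,\mathcal V\psi\rangle=\langle\psi_-,H^\eta\psi\rangle$. Since $\mathcal N_-$ is finite-dimensional,
$$ca^2\le\|\nabla\psi_-\|^2=|\langle\psi_-,\mathcal V\psi_-\rangle|\le a/|\mu|+CaY .$$

*Step 2: $d\le C(\varepsilon^\sigma+\varepsilon Y)$.* By duality, $d$ is the supremum of $|\langle g,\psi^c\rangle|$ over $g\perp\mathcal N$ with $\|g\|_{1+\sigma}\le1$. Write $g=H\phi$ as in Proposition 4.1(ii). Then
$$\langle g,\psi^c\rangle=\langle\phi,H^\eta\psi^c\rangle-\eta\langle\phi,\mathcal V\psi^c\rangle .$$
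The first term is at most $C\|H^\eta\psi^c\|_{1-\sigma}\le C\varepsilon^\sigma$. For the second, apply (3.5) to $\phi$ with $\eta=0$ and $s=\sigma$, and to $\psi^c$ with $s=1-\sigma$. This bounds it by
$$C\varepsilon\big(\|\psi^c\|_{-\sigma}+\|H^\eta\psi^c\|_{2-\sigma}\big)\le C\varepsilon(a+Y)+C\varepsilon^\sigma .$$
Now use Step 1.

*Step 3: $|\xi|\le C(1+R^{\sigma-1}Y)$.* For large $T$ we have $|\xi|\le C|\hat\psi_\xi|_{T+1}$. Since $\psi^c=0$ for $t\ge T+1$, this is at most $C(R^\sigma d+a/R)$. Now use Steps 1 and 2.

*Step 4.* Split the norm $Y$ at $\rho=\theta R$, where $1/R<\theta<1$. By the previous steps,
$$Y\le C(\theta R)^{1-\sigma}|\xi|+2\theta Rd+(\theta R)^{-\sigma}(R+a)\le C_\theta R^{1-\sigma}+C\big(\theta^{1-\sigma}+(\theta R)^{-\sigma}\big)Y,$$
with $C$ independent of $\theta$. Choose $\theta$ small and then $R$ large. We obtain
$$a+Y\le CR^{1-\sigma},\qquad d\le C\varepsilon^\sigma,\qquad|\xi|\le C .$$
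Hence, for $0\le t\le T-1$,
$$\|\psi\|_{L^2(\rho<e^{t+1})}\le C(e^t+a),\qquad|\hat\psi-\xi|_t\le C\big(e^{-\sigma t}+ae^{-t}+de^{\sigma t}\big).$$
Scaling back gives (7.2). ∎

**Self-adjointness.** Fix $\varepsilon$ and write $Z=Z_{\varepsilon,\mu}$. For $\phi_1,\phi_2$ in its domain,
$$\langle\chi_tL_\mu\phi_1,\phi_2\rangle-\langle\chi_t\phi_1,L_\mu\phi_2\rangle=B_t(\hat\phi_1,\hat\phi_2).$$
There is no contribution from infinity, by (3.1) and (3.2) with cutoffs of unit width. As $t\to-\infty$, $|\hat\phi_1'|_t$ stays bounded by (3.4). Since $\Omega$ vanishes on $\mathcal L_\varepsilon$, (4.1) shows that $B_t\to0$. So $Z$ is symmetric.

Let $z\notin\mathbb R$ and $\|f\|=1$. By Dirichlet's approximation theorem, there are $\varepsilon_n\to0$ with $(\varepsilon_n/\varepsilon)^{is_j}\to1$ for all $j$. Then $\mathcal L_{\varepsilon_n}\to\mathcal L_\varepsilon$. Along a subsequence,
$$\psi_n=(H_{\varepsilon_n,\mu}-z)^{-1}(1-\pi_{\varepsilon_n})f$$
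converges weakly to some $\phi$, and the elements $\xi_n$ given by Proposition 7.1 converge to some $\xi\in\mathcal L_\varepsilon$.

Let $J$ be $\alpha$-admissible, with compact support away from the other two planes. By (3.1) and (3.2), $(H^\alpha_{\varepsilon_n,\mu}+\Lambda)J\psi_n$ is bounded. Lemma 2.1 then shows that $J\phi$ lies in the domain of $H^\alpha_{0,\mu}$. Thus $\phi\in\mathcal D_\mu$. Passing to the limit in distributions off the planes gives $(L_\mu-z)\phi=f$ almost everywhere.

Passing to the limit in (7.2) gives, for all $r=e^t\le e^{-1}$,
$$\|\phi\|_{L^2(\rho<er)}\le Cr,\qquad|\hat\phi-\xi|_t\le Cr^\sigma,\qquad|\xi|\le C .\tag{7.3}$$
So $\phi$ lies in the domain of $Z$, and $Z-z$ is onto. Hence $Z$ is self-adjoint. Moreover, (7.3) holds for $\phi=(Z-z)^{-1}f$ with constants independent of $\varepsilon$ and of the unit vector $f$.

**The norm estimate.** For unit vectors $f,g$ put
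$$\psi=(H_{\varepsilon,\mu}-z)^{-1}(1-\pi_\varepsilon)f,\qquad\phi=(Z-\bar z)^{-1}g .$$
The matrix element to be estimated is
$$\langle g,\psi\rangle-\langle\phi,f\rangle=\langle L_\mu\phi,\psi\rangle-\langle\phi,H_{\varepsilon,\mu}\psi\rangle-\langle\pi_\varepsilon\phi,f\rangle .\tag{7.4}$$
Let $r=e^t=\varepsilon^{\sigma/4}$, with $\varepsilon$ small. By (7.1) and (7.3), the last term is $O(r+(\varepsilon/r)^\sigma)$. By (7.2) and (7.3), inserting $\chi_t$ into the first two inner products changes them by $O(r+\varepsilon^\sigma)$.

By (3.4), $\|L_\mu(\chi_t\phi)\|\le C/r$. Dilation by $1/r$ replaces $(\varepsilon,\mu)$ by $(\varepsilon/r,\mu r)$. Applying Lemma 3.2 to the dilate of $\chi_t\phi$, and using the symmetry of $H_{\varepsilon,\mu}$, we get
$$\langle\chi_t\phi,H_{\varepsilon,\mu}\psi\rangle=\langle L_\mu(\chi_t\phi),\psi\rangle+O\big(r^{-2}(\varepsilon/r)^\delta\big).$$
What remains of (7.4) is
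$$\langle\chi_tL_\mu\phi-L_\mu(\chi_t\phi),\psi\rangle=B_t(\hat\phi,\hat\psi).$$
By (7.2) and (7.3), both $\hat\phi$ and $\hat\psi$ are close on $[t,t+1]$ to elements of the same Lagrangian subspace $\mathcal L_\varepsilon$. So (4.1) gives $B_t(\hat\phi,\hat\psi)=O(r^\sigma+\varepsilon^\sigma/r)$.

Since $\delta\ge2\sigma$, all these errors are $O(\varepsilon^{\sigma^2/4})$. This proves Theorem 3. ∎
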